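# The P-Completeness of Matroid and Submodular Optimization

Claude

*Autonomous unpublished manuscript*

**Abstract**

Finding a basis of a matroid, intersecting two matroids, minimizing a submodular function and matching the greedy guarantee for submodular maximization all take polynomial time. Each needs polynomially many rounds of queries when the input is an oracle. These lower bounds depend on hiding a random partition from the algorithm. They do not exclude fast parallel algorithms that can read a shallow circuit for the oracle.

We show that such algorithms do not exist unless $\mathsf P=\mathsf{NC}$. Computing the rank of a partition matroid is $\mathsf P$-complete even if independence can be tested in $\mathsf{NC}$. Unweighted matroid intersection is $\mathsf P$-complete even if both rank functions are in $\mathsf{NC}$, and so is the minimization of an $\mathsf{NC}$ submodular function with marginals in $\{-1,0,1\}$. Finally, for monotone submodular functions in $\mathsf{NC}$ under a cardinality constraint, it is $\mathsf P$-hard to obtain a $(1-1/e-n^{-\gamma})$-approximation, for every constant $\gamma>0$.

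## 1 Introduction

Can the basic algorithms of matroid and submodular optimization be parallelized? The simplest of them builds a basis of a matroid by adding one element at a time. Karp, Upfal and Wigderson [KUW88] studied this task as a test of whether search reduces to decision in parallel. An independence test decides whether a partial solution extends to a full one, and the question is whether a fast parallel test yields a fast parallel search.

We consider four problems on a ground set $E$ of size $n$. In the *basis problem* we seek a maximum independent set of a matroid. In *matroid intersection* we seek a largest set that is independent in two matroids. A function $f:2^E\to\mathbb Q$ is *submodular* if $f(S)+f(S')\ge f(S\cup S')+f(S\cap S')$ for all $S,S'$. In *submodular minimization* we seek a minimizer of $f$. In *submodular maximization*, $f$ is also monotone, $f(\emptyset)=0$, and we maximize $f(S)$ subject to $|S|\le k$. The first three problems are solvable in polynomial time [Edm70, GLS81]. For the fourth, the greedy algorithm gives a $(1-1/e)$-approximation [NWF78].

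Many explicitly described cases have fast parallel algorithms. Minimum cuts with polynomially bounded capacities can be found in $\mathsf{RNC}$ [KUW86]. Intersection of matroids given by matrices is in $\mathsf{RNC}$ [NSV94], and was recently placed in $\mathsf{NC}$ [CGGRT26]. For submodular maximization, a $(1-1/e-\epsilon)$-approximation takes only $O(\epsilon^{-2}\log n)$ rounds of queries [BRS19, EN19, FMZ19].

In the oracle model, with polynomially many queries per round, all four problems are known to be hard. Karp, Upfal and Wigderson gave an $O(\sqrt n)$-round algorithm for the basis problem, since improved (see [KPS25]), and proved that $\tilde\Omega(n^{1/3})$ rounds are necessary even for partition matroids. Following [BS20], Chakrabarty, Chen and Khanna [CCK21] proved an $\tilde\Omega(n^{1/3})$ bound for matroid intersection with rank oracles and for submodular minimization with values in $[-n,n]$. For unrestricted values, a nearly linear bound holds [CGJS22]. Li, Liu and Vondrák [LLV20] proved that approaching $1-1/e$ requires polynomially many rounds.

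In each of these lower bounds, the instance is a simple function of a secret partition of $E$. An algorithm that is handed the partition solves the instance at once. It is therefore conceivable that the bounds reflect only the secrecy of the oracle, and that the problems become parallelizable whenever the oracle is given by a shallow circuit. The classical $\mathsf P$-completeness results do not exclude this. The hardness of minimum cut uses exponentially large capacities [GSS82], and the hardness of greedy procedures, such as that for maximal independent sets, concerns a prescribed lexicographically first solution [Coo85]. To our knowledge, no hardness was known in this setting for any of the four problems, with values polynomially bounded in the case of minimization.

We prove that all four remain inherently sequential when the algorithm has a full description of the instance.

**Our main results** As usual, $\mathsf{NC}$ refers to logspace-uniform circuits of polynomial size and polylogarithmic depth. A class of set functions $h_\sigma$, indexed by strings $\sigma$, is *$\mathsf{NC}$-represented* if the ground set of $h_\sigma$ has size polynomial in $|\sigma|$ and the map $(\sigma,S)\mapsto h_\sigma(S)$ is in $\mathsf{NC}$. For a class of matroids, we specify whether $h_\sigma$ is the independence predicate or the rank function. The depth restriction is what gives the question content, since a deep circuit could hide a $\mathsf P$-complete problem in a single oracle answer.

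For decision problems, $\mathsf P$-completeness is under logspace reductions. A search problem is *$\mathsf P$-hard* if every language in $\mathsf P$ has an $\mathsf{NC}$ algorithm making one call to it. We prove the following.

- Computing the rank is $\mathsf P$-complete, and finding a basis is $\mathsf P$-hard, for a class of partition matroids with $\mathsf{NC}$-represented independence (Theorem 2.1).
- Unweighted matroid intersection and matroid union are $\mathsf P$-complete for a class of matroids with $\mathsf{NC}$-represented rank functions. Minimization is $\mathsf P$-complete for an $\mathsf{NC}$-represented class of submodular functions with marginals in $\{-1,0,1\}$ (Theorem 3.1).
- For every constant $\gamma>0$, a $(1-1/e-n^{-\gamma})$-approximation is $\mathsf P$-hard for an $\mathsf{NC}$-represented class of monotone submodular functions (Theorem 4.1). In particular, the guarantee of the greedy algorithm is $\mathsf P$-hard to match.

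**Some consequences** By hardwiring $\sigma$, the same hardness holds when the input is a circuit of polylogarithmic depth for the oracle. The first result thus answers the search-versus-decision question for matroids outside the oracle model: unless $\mathsf P=\mathsf{NC}$, an $\mathsf{NC}$ test for extendibility does not yield an $\mathsf{NC}$ search. All our matroids are linear, so the parallel algorithms for matrices do not extend to linear matroids given by shallow circuits.

Randomization does not help unless $\mathsf P\subseteq\mathsf{RNC}$. Indeed, a bounded-error parallel algorithm for any of these problems would let us compute all gate values of a circuit in parallel and then check them.

**Techniques** Dobzinski and Vondrák [DV12a, DV12b] converted exponential query lower bounds into $\mathsf{NP}$-hardness by letting a hidden set be the list-decodable encoding of a satisfying assignment. A query that is sensitive to the hidden set can be decoded, and the decoded assignment can be verified. We use this device with a different witness and with many hidden sets. The $t$-th set, or *layer*, encodes the values of the first $t$ gates of a Boolean circuit. These values are hard to compute in parallel but easy to verify in parallel.

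The new difficulty is that a query may depend on many layers, and discovering them one after another would take polynomial depth. We need to jump directly to the last relevant layer, for every query and without error. For this we make the layers a small fraction of the ground set. We compare the density of a query on a layer with its density on the *whole* ground set, a comparison that does not involve the earlier layers. One parallel list-decoding step then finds the last layer on which the query is atypical, and with it all earlier layers. The rest of the work is to design instances whose values ignore the remaining layers. Here we adapt the increasing capacities of [KUW88], the interleaved nested matroids of [CCK21], and the penalties between consecutive layers of [LLV20].

**Open questions** Our reductions have a large polynomial blow-up, which we have not optimized. They do not recover the exponent $1/3$ of the oracle bounds. Would depth $n^{1/3-\epsilon}$ for the basis problem imply a polynomial parallel speedup for all of $\mathsf P$? Our representations are also designed for the reduction. It would be interesting to prove hardness for oracles given by Boolean formulas, or for sums of submodular functions of constant arity with small integer values.

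## 2 Bases of Partition Matroids

We begin with the basis problem. The encoding developed here is used again in Sections 3 and 4.

**Theorem 2.1.** *For every constant $\gamma>0$ there is a class of partition matroids with $\mathsf{NC}$-represented independence for which the following hold. Deciding whether the rank is at least a given number is $\mathsf P$-complete. Finding an independent set of size at least $1-n^{-\gamma}$ times the rank is $\mathsf P$-hard.*

**Proof sketch** The blocks of the matroid are the layers, and their capacities increase. Suppose that a set first exceeds a capacity at layer $t$. Then it is noticeably denser on layer $t$ than on layer $t-1$, so on one of the two its density differs from its overall density. Decoding reveals at least $t-1$ gate values, and one more gate can be evaluated directly. Hence every dependent set reveals a constraint that it violates. The output of the circuit determines the last capacity, and therefore the rank.

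### 2.1 The Encoding

We reduce from the circuit value problem, which is $\mathsf P$-complete [Lad75]. The input $C$ is a list of $T$ gates, each a constant or the NAND of two earlier gates. Let $b=(b_1,\dots,b_T)$ be their values, and write $b_{\le t}=(b_1,\dots,b_t)$. The task is to compute $b_T$. By adding unused gates, we assume that $T$ is even and $T\ge1000$. In all our classes, the string representing an instance is $C$ itself. Malformed strings represent a fixed trivial instance.

Fix $\gamma>0$. Let $p$ be the least prime that is at least $T^{\lceil150+11/\gamma\rceil}$, and set
$$E=\mathbb F_p^3,\qquad n=p^3,\qquad \theta=T^{-30},\qquad \Delta=2\theta n .$$
Then $p\ge\theta^{-5}$ and $n^{-\gamma}\le T^{-11}$. The prime $p$ is polynomial in $T$ and can be found in logarithmic space.

**The code** For $w\in\{0,1\}^t$ with $1\le t\le T$, let $P_w(X)=X^t+\sum_{i=1}^t w_iX^{i-1}\in\mathbb F_p[X]$. Distinct strings give distinct polynomials, of degree at most $T$. For an integer $1\le m<p$, define
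$$H_m(w)=\{(\alpha,u,v)\in E:\ uP_w(\alpha)+v\in\{0,1,\dots,m-1\}\}.$$
This is a Reed–Solomon code concatenated with a pairwise independent hash family, a standard type of construction (compare [STV01]). Note that $|H_m(w)|=p^2m$.

**Claim 2.2.** *If $w\ne w'$, then $|H_m(w)\cap H_{m'}(w')|\le\frac{m+T}{p}\,|H_{m'}(w')|$.*

*Proof.* If $P_w(\alpha)\ne P_{w'}(\alpha)$, then $(u,v)\mapsto(uP_w(\alpha)+v,\ uP_{w'}(\alpha)+v)$ is a bijection of $\mathbb F_p^2$. Such an $\alpha$ contributes $mm'$ points to the intersection. At most $T$ other values of $\alpha$ remain, and each contributes at most $pm'$ points. The total is at most $pm'(m+T)$. □

**Definition 2.3.** *A set $S\subseteq E$ is* balanced *on $H\subseteq E$ if $\bigl|\,|S\cap H|-|S||H|/n\,\bigr|\le\Delta$.*

**Lemma 2.4.** *Given $T$, $m$ and $S\subseteq E$, one can compute in $\mathsf{NC}$ a list of strings that includes every $w$ for which $S$ is not balanced on $H_m(w)$.*

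The proof is a parallel implementation of Sudan's algorithm [Sud97] and appears in Appendix A. We use the lemma in the following form.

**Lemma 2.5.** *Given $C$, $m$ and $S$, one can compute in $\mathsf{NC}$ an index $j\in\{0,\dots,T\}$ and the values $b_t$ for all $t\le\min\{j+1,T\}$, such that $S$ is balanced on $H_m(b_{\le t})$ whenever $j<t\le T$.*

*Proof.* Compute the list of Lemma 2.4. A string $w$ is a prefix of $b$ if and only if each $w_i$ is the output of gate $i$ when its inputs are read from $w$. We check this for all $w$ and $i$ in parallel. Let $j$ be the length of the longest prefix of $b$ in the list, or $0$ if there is none. If $j<T$, evaluate gate $j+1$ from this prefix. For $t>j$ the string $b_{\le t}$ is not in the list, so $S$ is balanced on $H_m(b_{\le t})$. □

**The layers** From now on, fix
$$m=10T\left\lfloor\frac{p}{10T^4}\right\rfloor,\qquad \delta=\frac mp,\qquad a=\delta n=p^2m,\qquad g=\frac a{10T}.$$
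Then $T^{-3}/2\le\delta\le T^{-3}$, and both $g$ and $a/2$ are integers. Also
$$g\ge \frac{n}{20T^4}>n^{1-\gamma}.\tag{1}$$
For $1\le t\le T$ define
$$H_t=H_m(b_{\le t}),\qquad F_t=H_1\cup\dots\cup H_t,\qquad A_t=H_t\setminus F_{t-1},$$
where $F_0=\emptyset$. The layers $A_t$ are disjoint, and $|A_1|=a$. Given $b_{\le t}$, the sets $H_i,F_i,A_i$ for all $i\le t$ can be computed in $\mathsf{NC}$.

**Claim 2.6.** *We have $a-g/10\le|A_t|\le a$. If $S$ is balanced on $H_t$, then $\bigl||S\cap A_t|-\delta|S|\bigr|\le g/10$.*

*Proof.* Since $(m+T)/p\le2T^{-3}$, Claim 2.2 gives $|H_t\setminus A_t|\le2T^{-2}a$. Moreover $\Delta\le4T^{-27}a\le T^{-2}a$. Both statements follow from $3T^{-2}a\le a/(100T)=g/10$. □

### 2.2 The Reduction

Define capacities
$$c_t=|A_t|-(T+1-t)g\quad(1\le t<T),\qquad c_T=|A_T|-(1-b_T)g .$$
By Claim 2.6, these are integers with $0\le c_t\le|A_t|$, and
$$c_t\ge c_{t-1}+9g/10\qquad(2\le t\le T).\tag{2}$$
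Let $M_C$ be the partition matroid in which $S$ is independent if and only if $|S\cap A_t|\le c_t$ for all $t$. Elements outside $F_T$ are unconstrained.

**Lemma 2.7.** *Given $C$ and $S$, independence of $S$ in $M_C$ can be tested in $\mathsf{NC}$.*

*Proof.* Apply Lemma 2.5 to obtain $j$, and test the constraints with $t\le\min\{j+1,T\}$. The gate values needed to compute their layers and capacities are available.

It remains to show that a dependent set fails one of these tests. Let $t$ be the first index at which it violates a constraint, and suppose $t\ge j+2$. Then $S$ is balanced on both $H_{t-1}$ and $H_t$. By Claim 2.6 and (2),
$$|S\cap A_t|\le|S\cap A_{t-1}|+g/5\le c_{t-1}+g/5<c_t,$$
a contradiction. □

*Proof of Theorem 2.1.* The greedy algorithm computes the rank in polynomial time. For hardness, put $r=n-gT(T+1)/2$, which is computable in logarithmic space. The rank of $M_C$ is
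$$n-\sum_{t=1}^T(|A_t|-c_t)=r+b_Tg .$$
Thus it is at least $r+1$ exactly when $b_T=1$.

If $b_T=1$, an independent set within a factor $1-n^{-\gamma}$ of the rank has size at least $r+g-n^{1-\gamma}$, which exceeds $r$ by (1). If $b_T=0$, no independent set is this large. □

## 3 Matroid Intersection and Submodular Minimization

With access to the rank function, a basis is easy to find in parallel: take the positions at which the rank of an initial segment of $E$ increases. We now show that rank functions do not help once there are two matroids.

**Theorem 3.1.** *For every constant $\gamma>0$, each of the following problems is $\mathsf P$-complete for some class of instances in which the function $f$, or both rank functions, are $\mathsf{NC}$-represented.*

1. *Decide whether a submodular function $f$, with $f(\emptyset)=0$ and all marginals in $\{-1,0,1\}$, takes a negative value.*
2. *Decide whether the ground set of two matroids can be partitioned into an independent set of each.*
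3. *Decide whether two matroids have a common independent set of a given size.*

*Moreover, it is $\mathsf P$-hard to find a set minimizing $f$ within additive error $n^{1-\gamma}$, or a common independent set within a factor $1-n^{-\gamma}$ of the maximum size.*

**Proof sketch** Deleting the layers one at a time gives a decreasing chain of sets. As in [CCK21], one matroid constrains the even members of the chain and the other constrains the odd members. A small query violates no constraint. For a large query, the amount of violation decreases along the balanced layers, so its maximum is attained among the decoded ones. When the circuit outputs $1$, we give the last constraint to both matroids. This lowers the minimum of the associated submodular function below zero.

### 3.1 The Matroids

Let $U_t=E\setminus F_t$ for $0\le t\le T$, so that $E=U_0\supseteq U_1\supseteq\dots\supseteq U_T$. Put
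$$s=\frac a2-g,\qquad d_0=\left\lceil\frac{n-s}2\right\rceil,\qquad d_t=d_0-ts .$$
Since $\delta\le T^{-3}$,
$$d_t\ge d_T\ge\frac n2-\frac{(T+1)a}2\ge\Bigl(\frac12-\frac1{20T}\Bigr)n>0 .\tag{3}$$

Let $J_0=\{0,2,\dots,T\}$. Let $J_1=\{1,3,\dots,T-1\}$ if $b_T=0$, and add $T$ to $J_1$ if $b_T=1$. For $i\in\{0,1\}$, let $M_i$ be the nested matroid whose independent sets satisfy $|S\cap U_t|\le d_t$ for all $t\in J_i$. Define
$$\ell_t(S)=|S\cap U_t|-d_t,\qquad \nu_i(S)=\max\bigl(\{0\}\cup\{\ell_t(S):t\in J_i\}\bigr).$$

The rank function of $M_i$ is $r_i(S)=|S|-\nu_i(S)$. Clearly at least $\nu_i(S)$ elements must be removed from $S$ to make it independent. Conversely, $\nu_i(S)\le|S|$ by (3), and we can remove the $\nu_i(S)$ elements of $S$ that lie deepest in the chain. Each set $S\cap U_t$ then becomes empty or loses $\nu_i(S)$ elements, so all constraints of $M_i$ hold.

**Lemma 3.2.** *Given $C$ and $S$, the values $r_0(S)$ and $r_1(S)$ can be computed in $\mathsf{NC}$.*

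*Proof.* If $|S|\le d_T$, then all $\ell_t(S)\le0$ and both ranks equal $|S|$. Suppose $|S|>d_T$, and apply Lemma 2.5 to obtain $j$. If $j\ge T-1$, we know all of $b$ and evaluate the definition.

Otherwise, note that (3) gives $\delta|S|\ge a/2-g/2$. For every $t>j$, Claim 2.6 then yields $|S\cap A_t|\ge a/2-g/2-g/10\ge s$. Since
$$\ell_t(S)-\ell_{t-1}(S)=s-|S\cap A_t|,\tag{4}$$
we get $\ell_j(S)\ge\ell_{j+1}(S)\ge\dots\ge\ell_T(S)$. Each $J_i$ contains $j$ or $j+1$, so the maximum defining $\nu_i(S)$ can be restricted to indices $t\le j+1$. We know the sets $U_t$ for these indices. Their membership in $J_i$ does not depend on $b_T$, because $j+1<T$. □

### 3.2 The Reduction

Define
$$f(S)=r_0(S)+r_1(S)-|S|=|S|-\nu_0(S)-\nu_1(S).$$
This function is submodular, vanishes at $\emptyset$, and has marginals in $\{-1,0,1\}$. By Lemma 3.2 it is $\mathsf{NC}$-represented.

**Lemma 3.3.** *If $b_T=0$, then $\min f=0$. If $b_T=1$, then $\min f\le-a/5$.*

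*Proof.* Let $b_T=0$. If $\nu_0(S)=0$ or $\nu_1(S)=0$, then $f(S)\ge0$, since $\nu_i(S)\le|S|$. Otherwise $\nu_0(S)+\nu_1(S)=\ell_{t'}(S)+\ell_t(S)$ for some $t'<t$, because $J_0$ and $J_1$ are disjoint. Using $d_{t'}\ge d_{t-1}$ and Claim 2.6,
$$
\begin{aligned}
f(S)&=|S\setminus U_{t'}|-|S\cap U_t|+d_{t'}+d_t\\
&\ge-(n-|F_t|)+2d_0-(2t-1)s\\
&\ge(2d_0-n+s)+t\,(a-g/10-2s).
\end{aligned}
$$
The first term is nonnegative by the choice of $d_0$, and the second because $a-2s=2g$.

Now let $b_T=1$. Then $T\in J_0\cap J_1$, so
$$f(U_T)\le2d_T-|U_T|\le2d_0-n+T(a-2s)\le1-s+a/5\le-a/5 .$$
The last step uses $s\ge0.49a$ and $a\ge100$. □

*Proof of Theorem 3.1.* All three problems are in $\mathsf P$ [Edm70, GLS81]. Lemma 3.3 proves the hardness of the first.

By the matroid union theorem (see [Sch03]), the largest union of an independent set of $M_0$ and an independent set of $M_1$ has size
$$\min_S\bigl(|E\setminus S|+r_0(S)+r_1(S)\bigr)=n+\min f .$$
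So $E$ can be partitioned as required exactly when $b_T=0$. Since $\mathsf P$ is closed under complement, the second problem is $\mathsf P$-complete.

For the third problem, take $M_0$ and the dual of $M_1$. The dual has rank function $r_1^*(S)=|S|+r_1(E\setminus S)-r_1(E)$, which is in $\mathsf{NC}$. By the matroid intersection theorem [Edm70], the largest common independent set has size
$$\min_S\bigl(r_0(S)+r_1^*(E\setminus S)\bigr)=\nu_1(E)+\min f .$$
Since $|A_t|\ge s$ for all $t$, equation (4) shows that $\ell_t(E)$ is nonincreasing in $t$. Hence $\nu_1(E)=\ell_1(E)=n-a-d_1$, a positive number computable in logarithmic space. A common independent set of this size exists exactly when $b_T=0$.

Finally, the optima in the two cases differ by at least $a/5$, which exceeds $n^{1-\gamma}$ by (1). An approximate solution of either kind therefore determines $b_T$. □

## 4 Submodular Maximization under a Cardinality Constraint

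Our last result concerns the guarantee of the greedy algorithm. The algorithm may return any sufficiently good set, and need not imitate the greedy choices.

**Theorem 4.1.** *For every constant $\gamma>0$ there is an $\mathsf{NC}$-represented class of monotone submodular functions, with $f(\emptyset)=0$, for which it is $\mathsf P$-hard to find a $(1-1/e-n^{-\gamma})$-approximate solution of $\max\{f(S):|S|\le k\}$.*

**Proof sketch** We plant an optimal set of value almost $1$ inside an encoding of the whole computation. A set of size $k$ that does not reveal this encoding has value at most about $1-1/e$. Following [LLV20], we also penalize a set whenever it meets a layer in noticeably more elements than the preceding layer, counting a zeroth layer as empty. A set that is balanced on the last layer must rise from zero somewhere, and the resulting penalty pushes it below $1-1/e$. Thus every good solution reveals the computation. Two consecutive balanced layers incur no penalty, which lets us evaluate the function.

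### 4.1 The Objective Function

Set
$$\epsilon=T^{-12},\qquad m'=\lfloor p/T^{14}\rfloor,\qquad \delta'=m'/p,\qquad k=\lfloor\delta'n/2\rfloor,\qquad q=1-1/k .$$
We have $T^{-14}/2\le\delta'\le T^{-14}$ and $k\ge T^{-15}n$, hence $\Delta\le2T^{-15}k$. It follows that
$$\delta'(T+1)k+\Delta\le\epsilon k,\qquad 2T\Delta\le\delta k/2,\qquad 1/k\le T^{-12}.\tag{5}$$

Let $H'=H_{m'}(b)$. By Claim 2.2, $|H'\cap F_{T-1}|\le2T^{-2}|H'|$. So $H'\setminus F_{T-1}$ has at least $k$ elements, and we let $B$ consist of the first $k$ of them in lexicographic order.

**The planted set** With $i_0=\lfloor\epsilon k\rfloor$, define
$$\psi(i)=\begin{cases}q^i,&0\le i\le i_0,\\ q^{i_0}\bigl(1-(i-i_0)/k\bigr),&i_0\le i\le k.\end{cases}$$
The difference $\psi(i+1)-\psi(i)$ equals $-q^{\min\{i,i_0\}}/k$. Thus $\psi$ is decreasing and convex, with $\psi(0)=1$ and $0\le\psi(k)\le\epsilon$.

**The penalty** Let
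$$\rho(z)=\begin{cases}0,&z\le0,\\ z^2,&0\le z\le k,\\ 2kz-k^2,&z\ge k.\end{cases}$$
The derivative of $\rho$ lies in $[0,2k]$ and is $2$-Lipschitz. Put $N_0(S)=0$ and $N_t(S)=|S\cap H_t|$, and define
$$W(S)=1+\frac1{8Tk^2}\sum_{t=1}^{T-1}\rho\bigl(N_t(S)-N_{t-1}(S)-2\Delta\bigr).$$
We have $W\ge1$ and $W(\emptyset)=1$. Since $B$ is disjoint from $F_{T-1}$, the value $W(S)$ depends only on $S\setminus B$. The objective function is
$$f(S)=1-\max\{R(S),\epsilon\},\qquad\text{where}\quad R(S)=\psi(|S\cap B|)\,q^{|S\setminus B|}\,W(S).$$

**Lemma 4.2.** *The function $f$ is monotone and submodular, $f(\emptyset)=0$, and $\max f=f(B)=1-\epsilon$.*

*Proof.* Let $x,y\notin S$ be distinct, and write
$$D_x=W(S+x)-W(S),\qquad D_{xy}=W(S+x+y)-W(S+x)-W(S+y)+W(S).$$
Adding an element changes each argument of $\rho$ by $-1$, $0$ or $1$, and the change does not depend on $S$. The bounds on $\rho'$ therefore give
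$$|D_x|\le\frac1{4k},\qquad|D_{xy}|\le\frac1{4k^2}.\tag{6}$$

Let $V(S)=q^{|S\setminus B|}W(S)$, and suppose $x,y\notin B$. After division by $q^{|S\setminus B|}$, the first difference of $V$ in $x$ is
$$-W(S)/k+qD_x\le0,$$
and its second difference in $x,y$ is
$$\frac{W(S)}{k^2}-\frac qk(D_x+D_y)+q^2D_{xy}\ge\frac1{k^2}-\frac1{2k^2}-\frac1{4k^2}>0 .$$

So $R$ is a product of two nonnegative, nonincreasing, supermodular functions, one of $S\cap B$ and one of $S\setminus B$. It is nonincreasing. Its second difference is nonnegative when $x,y$ are on the same side of $B$. When they are on opposite sides, the second difference is a product of two nonpositive first differences, and is again nonnegative.

Hence $1-R$ is monotone submodular, and so is its truncation $f=\min\{1-R,\,1-\epsilon\}$. Finally, $R(\emptyset)=1$ and $R(B)=\psi(k)\le\epsilon$. □

Given $S$, apply Lemma 2.5 with $m$ and with $m'$, obtaining indices $j$ and $j'$. We say that $S$ is *revealing* if $\max\{j,j'\}\ge T-1$. In that case the algorithm of Lemma 2.5 outputs all of $b$.

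**Claim 4.3.** *If $S$ is not revealing and $|S|\le(T+1)k$, then $R(S)=q^{|S|}W(S)$.*

*Proof.* The set $S$ is balanced on $H'$. By (5), $|S\cap B|\le|S\cap H'|\le\delta'|S|+\Delta\le\epsilon k$. Hence $|S\cap B|\le i_0$ and $\psi(|S\cap B|)=q^{|S\cap B|}$. □

**Lemma 4.4.** *Given $C$ and $S$, the value $f(S)$ can be computed exactly in $\mathsf{NC}$.*

*Proof.* Suppose first that $|S|>(T+1)k$, so that $\lambda=|S\setminus B|/k\ge T$. By (6), $W(S)\le1+\lambda/4$. Then $R(S)\le e^{-\lambda}(1+\lambda/4)\le\epsilon$, and $f(S)=1-\epsilon$.

Now let $|S|\le(T+1)k$. If $S$ is revealing, we compute all the sets from $b$ and evaluate the definition. If it is not, Claim 4.3 leaves only $W(S)$ to be computed. For $t\ge j+2$, both $N_t(S)$ and $N_{t-1}(S)$ are within $\Delta$ of $\delta|S|$, so the $t$-th term of $W(S)$ vanishes. The other terms involve only $H_1,\dots,H_{j+1}$, which we know.

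All numbers involved are rationals of polynomial bit length, and the sums and powers can be computed in $\mathsf{NC}$. □

### 4.2 The Reduction

*Proof of Theorem 4.1.* Let $S$ be a $(1-1/e-n^{-\gamma})$-approximate solution. By monotonicity, we may add arbitrary elements so that $|S|=k$. By Lemma 4.2,
$$f(S)\ge(1-1/e-n^{-\gamma})(1-\epsilon)\ge1-1/e-T^{-11}-T^{-12}.\tag{7}$$
We show that $S$ is revealing, so that $b_T$ can be computed from it in $\mathsf{NC}$.

Suppose it is not. Then $j\le T-2$, so $S$ is balanced on $H_{T-1}$ and $N_{T-1}(S)\ge\delta k-\Delta$. The $T-1$ arguments of $\rho$ in $W(S)$ sum to
$$N_{T-1}(S)-2(T-1)\Delta\ge\delta k-2T\Delta\ge\delta k/2,$$
by (5). One of them is therefore at least $\delta k/(2T)$. As $\rho$ is nonnegative and nondecreasing,
$$W(S)\ge1+\frac{\delta^2}{32T^3}\ge1+\frac{T^{-9}}{128}\ge1+T^{-10}.$$
Claim 4.3 and the inequality $q^{k-1}\ge1/e$ now give
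$$R(S)=q^kW(S)\ge\frac{(1-T^{-12})(1+T^{-10})}e\ge\frac1e+\frac{T^{-10}}6 .$$
Thus $f(S)\le1-1/e-T^{-10}/6$. This contradicts (7), because $T\ge1000$. □

## A Proof of Lemma 2.4

We reduce the problem to finding the low-degree polynomials that pass through many points of a small set, and then apply Sudan's method. We use one external fact: a nonzero solution of a homogeneous linear system over $\mathbb F_p$, if there is one, can be found in $\mathsf{NC}$ [BGH82, Mul87]. In this appendix, $m$ is any integer with $1\le m<p$.

**The set of points** For $z\in\mathbb F_p$, define a real function on $\mathbb F_p^2$ by
$$\phi_z(u,v)=\mathbf 1\bigl[uz+v\in\{0,\dots,m-1\}\bigr]-m/p .$$
Under the uniform measure, each $\phi_z$ has mean zero and norm at most $1$. For $z\ne z'$ the pair $(uz+v,uz'+v)$ is uniform, so $\phi_z$ and $\phi_{z'}$ are orthogonal. Let
$$\xi(\alpha,z)=\frac1{p^2}\sum_{(u,v):\,(\alpha,u,v)\in S}\phi_z(u,v).$$
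Then $|\xi|\le1$, and Bessel's inequality gives $\sum_z\xi(\alpha,z)^2\le1$ for each $\alpha$. Hence the set
$$L=\{(\alpha,z):|\xi(\alpha,z)|\ge\theta\}$$
has at most $p\theta^{-2}$ points. It can be computed in $\mathsf{NC}$ by counting.

Suppose that $S$ is not balanced on $H_m(w)$, and write $P=P_w$. Then
$$\Bigl|\frac1p\sum_\alpha\xi(\alpha,P(\alpha))\Bigr|=\frac1n\Bigl||S\cap H_m(w)|-\frac mp|S|\Bigr|>2\theta .$$
Consequently $(\alpha,P(\alpha))\in L$ for at least $\theta p$ values of $\alpha$.

**Interpolation** Consider polynomials $Q(X,Y)$ over $\mathbb F_p$ with $\deg_XQ\le\lfloor\theta p/2\rfloor$ and $\deg_YQ\le2\theta^{-3}$. They have more than $p\theta^{-2}$ coefficients, so we can find in $\mathsf{NC}$ a nonzero such $Q$ that vanishes on $L$. Since $p\ge\theta^{-5}$, the degree of $Q(X,P(X))$ is at most
$$\theta p/2+2T\theta^{-3}<\theta p .\tag{8}$$
This polynomial has at least $\theta p$ roots, so it is zero.

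**Root finding** Write $Q=(Y-P)^\mu\tilde Q$ with $\tilde Q(X,P(X))\ne0$. Here $1\le\mu\le2\theta^{-3}<p$. Let $G=\partial_Y^{\mu-1}Q$ and $G'=\partial_YG$. Then
$$G(X,P(X))=0,\qquad G'(X,P(X))=\mu!\,\tilde Q(X,P(X))\ne0 .$$
The second polynomial also obeys the degree bound (8), so it is nonzero at some $\alpha\in\mathbb F_p$. Put $\beta=P(\alpha)$.

Given $(\mu,\alpha,\beta)$, we recover $P$ by Newton iteration in $\mathbb F_p[Z]/(Z^{T+1})$:
$$\pi_0=\beta,\qquad\pi_{i+1}=\pi_i-\frac{G(\alpha+Z,\pi_i)}{G'(\alpha+Z,\pi_i)} .$$
The denominator has constant term $G'(\alpha,\beta)\ne0$, so it is invertible. Expanding $G(\alpha+Z,P(\alpha+Z))=0$ around $\pi_i$ shows that if $\pi_i-P(\alpha+Z)$ is divisible by $Z^h$, with $h\ge1$, then $\pi_{i+1}-P(\alpha+Z)$ is divisible by $Z^{2h}$. After $\lceil\log_2(T+1)\rceil$ steps we have $P(\alpha+Z)$, and hence $P$.

Each step evaluates two explicit polynomials and inverts a truncated power series. Both operations are in $\mathsf{NC}$, the inversion by summing a geometric series.

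The algorithm runs this iteration for all of the polynomially many triples $(\mu,\alpha,\beta)$ in parallel, abandoning a triple if a denominator is not invertible. It outputs each string $w$ whose polynomial $P_w$ appears among the results. By the argument above, the list includes every $w$ for which $S$ is not balanced on $H_m(w)$. □
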